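# THE LIMIT LAWS OF KERNEL RANDOM MATRICES

Claude

*Autonomous unpublished manuscript*

We determine which probability measures can be the limiting spectral distribution of an $n\times n$ matrix with entries $f(X_i'X_j)$, where the $X_i$ are independent and uniform on the unit sphere of $\mathbb R^p$ and $p\to\infty$. No relation between $n$ and $p$ is assumed, and $f$ is an arbitrary measurable function that may change with $n$.

The limits are exactly the free convolutions of a freely infinitely divisible law with the spectral law of a Lévy–Khintchine random matrix. The first factor is read from the eigenvalues of the kernel and the second from its values. We give a necessary and sufficient condition for convergence. For the Gaussian kernel with exponentially many points, there are three phases, with explicit boundaries.

The proof rests on a self-consistent equation for kernel matrices on general probability spaces. This equation also covers anisotropic data with dependent coordinates.

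**1. Introduction.** Many nonlinear methods of multivariate analysis start from the spectrum of a kernel matrix $M_{i,j}=k(X_i,X_j)$. When the kernel and the law of the data are fixed, the large eigenvalues of $M/n$ converge to those of an integral operator [19]. When the dimension is fixed and the range of the kernel shrinks to the distance between neighbors, the spectrum reflects the local geometry of a Poisson process [8].

El Karoui [15] found a different picture in high dimension. For $n\asymp p$ and a locally smooth kernel, $M$ behaves like a sample covariance matrix. Cheng and Singer [11] and Do and Vu [12] allowed kernels that vary on the scale of a typical inner product. The limit is then the free convolution of a Marčenko–Pastur law and a semicircle law. Lu and Yau [20] obtained the same family for spherical data with $n\asymp p^\ell$ (see also [21]). Dubova, Lu, McKenna and Yau [14] extended this to i.i.d. coordinates, and general covariances were treated for $n\asymp p^2$ in [22]. For threshold kernels of bounded mean degree and $p\gg\log n$, Cao and Zhu [10] obtained a law outside this family, that of a sparse Erdős–Rényi graph.

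Each of these results fixes a range of growth for $n$ and a class of kernels. The question behind them is what a high-dimensional kernel matrix can look like in general, and which features of the kernel decide it. A second question, raised in [15], is what remains when the data do not lie near a sphere and are not almost orthogonal.

Theorem 2.2 answers the first question for spherical data. The possible limits are
$$W_\Pi\boxplus\rho_{\gamma,\sigma^2,\nu}.$$
Here $\rho_{\gamma,\sigma^2,\nu}$ is any freely infinitely divisible law, and $W_\Pi$ is the limit law of a sparse or heavy-tailed matrix with independent entries. There are two Lévy measures: $\nu$ records the eigenvalues of the kernel and $\Pi$ records its values. An uncertainty principle, valid as soon as $p\to\infty$, keeps them from interacting.

Theorem 2.1 addresses the second question. It replaces geometric assumptions on the data by an expansion condition on the kernel. Corollary 2.1 treats the Gaussian kernel, and Theorem 2.3 verifies the expansion condition for data $X_i=\Sigma^{1/2}Y_i$ with a smooth density. Section 3 discusses the scope of the results.

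**2. Limit laws of kernel random matrices.** We do not expand the kernel in a series, since nothing is assumed about its smoothness or degree. Instead we add one point to the sample and find the law of the quadratic form in the Schur complement. This is the cavity method, as used for sparse graphs in [9].

2.1. *Some results on the limiting objects.* The Stieltjes transform of a law $F$ is $m_F(z)=\int(\lambda-z)^{-1}dF(\lambda)$. A Lévy measure is a measure on $\mathbb R\setminus\{0\}$ that integrates $1\wedge t^2$.

2.1.1. *Freely infinitely divisible laws.* By [6], these are the laws $\rho=\rho_{\gamma,\sigma^2,\nu}$ with $R$-transform
$$\mathcal R(w)=\gamma+\sigma^2w+\int\Big(\frac t{1-tw}-\frac t{1+t^2}\Big)d\nu(t),$$
where $\nu$ is a Lévy measure. For any law $W$, the Stieltjes transform $m$ of $W\boxplus\rho$ satisfies
$$m(z)=m_W\big(z-\mathcal R(-m(z))\big),\qquad \operatorname{Im}z>0.\tag{1}$$
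Free convolution is weakly continuous, and $\rho$ depends continuously on $\gamma$ and on the finite measure $\sigma^2\delta_0+(1\wedge t^2)\nu$. If $W\boxplus\rho$ has an atom of mass at least $1-\kappa>0$, then so do $W$ and $\rho$ [7].

2.1.2. *Lévy–Khintchine matrices.* Let $\Pi$ be a Lévy measure on $(0,\infty)$, and let $(\xi_j)$ be a Poisson process of intensity $\Pi$. Consider symmetric matrices with zero diagonal and i.i.d. entries above it, whose squared row norms converge in law to $\sum\xi_j^2$. Jung [17] showed that they have a symmetric limiting spectral distribution $W_\Pi$. Its Stieltjes transform is $\mathbf EZ$, where $Z$ is a diagonal resolvent entry of a random self-adjoint operator and
$$Z\overset d=-\Big(z+\sum_j\xi_j^2Z_j\Big)^{-1}.\tag{2}$$
The $Z_j$ are independent copies of $Z$, independent of $(\xi_j)$. The case $\Pi=c\delta_1$ gives the Erdős–Rényi graph of mean degree $c$. The case $\Pi(s,\infty)=s^{-a}$ gives the heavy-tailed law of [5].

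2.1.3. *Notation.* We write $F_A$ for the empirical spectral distribution of $A$. The Lévy distance between $F_A$ and $F_B$ is at most $\operatorname{rank}(A-B)/n$, and at most $(\|A-B\|_F^2/n)^{1/3}$ ([3], Appendix A). By interlacing, a perturbation of rank $r$ changes the number of eigenvalues in an interval by at most $r$. We call these facts the perturbation inequalities. They show, for instance, that $W_\Pi$ is the limit, as $\varepsilon\to0$, of the laws obtained by restricting $\Pi$ to $[\varepsilon,1/\varepsilon]$.

All objects may depend on $n$, except the constants $C,K$. If the data have law $P$, we put $\mu=nP$. Norms are those of $L^q(\mu)$, and $\langle\phi,\psi\rangle=\int\phi\psi\,d\mu$ is bilinear. For a kernel $k$, let $k_x=k(x,\cdot)$ and $T_k\phi(x)=\langle k_x,\phi\rangle$. Define
$$\chi(k)=\sup\{\|T_k\varphi\|_2:\ \|\varphi\|_1\le1,\ \|\varphi\|_\infty\le1\},$$
where $\varphi$ is complex-valued. This seminorm measures the action of $T_k$ on sets containing about one sample point.

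For symmetric $k$, we have $\chi(k)\le\min(\|T_k\|,\sup_x\|k_x\|_2)$, and $|k|\le k'$ implies $\chi(k)\le\chi(k')$. Also,
$$\int_{|T_k\psi|>\delta}|T_k\psi|\,d\mu\le\chi(k)\|\psi\|_2\qquad\text{if }\chi(k)\|\psi\|_2\le\delta.\tag{3}$$
Indeed, if $B=\{|T_k\psi|>\delta\}$, duality bounds the integral by $\chi(k)\|\psi\|_2\max(1,\mu(B))$. This bound rules out $\mu(B)>1$.

2.2. *Kernel matrices on a general probability space.* Fix $z=\mathrm i\eta$. A measurable family of laws of complex variables $(Z_x)$ is called *admissible* if $\operatorname{Im}Z_x\ge0$, $|Z_x|\le2/\eta$, and the function $m(x)=\mathbf EZ_x$ satisfies $|m-\mathrm i/\eta|\le1/(4\eta)$. The distance between two families is the $P$-average of their Wasserstein-1 distances. We identify $m$ with multiplication by $m$.

THEOREM 2.1 (Self-consistent equation). *Let $X_1,\dots,X_n$ be i.i.d. with law $P$ on a standard Borel space. Let $k$ be a real symmetric kernel, $T=T_k$, and $M_{i,j}=k(X_i,X_j)1_{i\ne j}$. Assume that:*

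(a) *$|k|\le K$, and $\|k_x\|_2\le K$ for all $x$.*

(b) *$\chi(k)\to0$ and $\chi(k^2)\to0$, where $k^2$ is the pointwise square.*

*Fix $\eta\ge10K$. Up to null sets, exactly one admissible family satisfies*
$$Z_x\overset d=-\Big[z+\big\langle k_x,(1+mT)^{-1}mk_x\big\rangle+\sum_jk(x,w_j)^2Z_{w_j}-\langle k_x^2,m\rangle\Big]^{-1}.\tag{4}$$
*Here $(w_j)$ is a Poisson process of intensity $\mu$, whose points carry conditionally independent marks $Z_{w_j}$. For this family,*
$$\frac1n\operatorname{trace}(M-z)^{-1}-\int m\,dP\to0\qquad\text{in probability.}$$

The second term in the bracket is of Marčenko–Pastur type. Terms of this kind are used as approximations in the physics of Euclidean random matrices [16]. The last two terms form a centered version of the sum in (2). We will show that the former is the mean of the Schur quadratic form and the latter is its fluctuation.

PROOF OF THEOREM 2.1.

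(A) *Study of the equation.* Let $m$ come from an admissible family. We have
$$1+mT=\big[1+(m-\mathrm i/\eta)T(1+\mathrm iT/\eta)^{-1}\big](1+\mathrm iT/\eta).$$
Hence $\|(1+mT)^{-1}\|\le4/3$, and
$$D_m=T(1+mT)^{-1}=(1+Tm)^{-1}T$$
has norm at most $4\eta/3$. The kernel of $D_m$ is symmetric, and its rows $(1+Tm)^{-1}k_x$ have norm at most $4K/3$. Put $R_m=(1+mT)^{-1}m$.

The two inner products in (4) contribute at most $3K^2/\eta$ in modulus. The Poisson sum has nonnegative imaginary part and mean modulus at most $2K^2/\eta$. So the bracket has imaginary part at least $\eta/2$, and the right side of (4) defines a map $\Psi$ of the admissible families into themselves.

For two admissible families,
$$\langle k_x,(R_m-R_{m'})k_x\rangle=\int D_m(x,w)(m-m')(w)D_{m'}(x,w)\,d\mu(w).$$
Its $L^1(P)$ norm is at most $\frac{16}9K^2\|m-m'\|_{L^1(P)}$. Use the same Poisson points for both families and couple the marks optimally. Then $\Psi$ has Lipschitz constant at most $4\eta^{-2}(2+\frac{16}9)K^2<1/2$. This proves existence and uniqueness.

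Let $G=(M-z)^{-1}$. From now on, $\mathcal L_x$ is the law of $G_{11}$ given $X_1=x$, and $m(x)$ is its mean. By the Schur formula, $|m-\mathrm i/\eta|\le K^2/\eta^3$, so $\mathcal L$ is admissible. The variable $n^{-1}\operatorname{trace}G$ has mean $\int m\,dP$, and its variance is $O(1/n)$ by the Efron–Stein inequality. It therefore suffices to show that the distance from $\mathcal L$ to $\Psi\mathcal L$ tends to zero. We may pass to subsequences.

(B) *A priori bounds.* Add two independent points $X_0,X_*$. Let $G^+$ be the resolvent with $X_0$ added, and $\hat G$ the resolvent with both added. For a kernel $u$, write $\mathbf u_x=(u(x,X_j))_{1\le j\le n}$ and $\mathbf u=\mathbf u_{X_0}$. Put $v_i(x)=(G\mathbf k_x)_i$. If $G^{(i)}$ is the resolvent without $X_i$, padded with zeros, then
$$G=G^{(i)}+\frac{Ge_ie_i'G}{G_{ii}},\qquad G^+_{00}=\frac{-1}{z+\mathbf k'G\mathbf k},\qquad G^+_{0i}=-G^+_{00}v_i(X_0).\tag{5}$$
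Let $\rho_i=\eta+\eta^{-1}\sum_{j\ne i}k(X_i,X_j)^2$, the sum being over the enlarged sample. By (a), every moment of $\rho_i$ is bounded. Each of our resolvents satisfies
$$|G_{ii}|^{-1}\le\rho_i,\qquad\sum_j|G_{ij}|^2\le|G_{ii}|/\eta\le\eta^{-2}.\tag{6}$$
We claim that
$$\Xi=\sum_i\frac{|v_i(X_0)|^2}{|G_{ii}|^2}\ \text{ has bounded moments},\qquad \mathbf E\frac{\|v_1\|_2^4}{|G_{11}|^2}\le C.\tag{7}$$

First, $\Xi\le\rho_0^2\sum_i|G^+_{0i}|^2\rho_i^2$. The weights $\eta^2|G^+_{ij}|^2$ are symmetric and substochastic. By Jensen's inequality and exchangeability, the $q$th moment of the last sum is at most $\eta^{-2q}\mathbf E\rho_0^{2q}$.

Second, the expectation in (7) equals $n^2\mathbf E|v_1(X_0)v_1(X_*)/G_{11}|^2$. By (5),
$$|v_1(X_0)|\le\rho_0\big(|\hat G_{10}|+\rho_*|\hat G_{1*}\hat G_{*0}|\big),$$
and likewise with $0$ and $*$ exchanged. So the integrand is at most a constant times a finite sum of terms $\rho_d^{\,q}|\hat G_{ab}|^2|\hat G_{bc}|^2$, with $d\in\{a,b,c\}=\{1,0,*\}$. Average such a term over all triples of distinct indices, and apply (6) to the two indices other than $d$. Its expectation is $O(n^{-2})$, which proves (7).

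• *A concentration criterion.* Let $u$ be a deterministic complex kernel such that
$$|u|\le C,\qquad\int\|u_x\|_2^2\,dP\le C,\qquad\max_i|(G\mathbf u)_i|\to0\ \text{ in probability}.\tag{8}$$
Then
$$\mathbf E\big|\mathbf u'G\mathbf k-\mathbf E(\mathbf u'G\mathbf k\mid X_0)\big|\to0.\tag{9}$$
Indeed, the event $\|u_{X_0}\|_2>L$ contributes $O(1/L)$. On its complement, $|\mathbf u|$ has bounded moments. Removing $X_i$ changes $\mathbf u'G\mathbf k$ by $(G\mathbf u)_iv_i(X_0)/G_{ii}$. So Efron–Stein bounds the conditional variance by $\mathbf E(\max_i|(G\mathbf u)_i|^2\,\Xi\mid X_0)$. By (7) and (8), the mean of this bound over the complement tends to zero.

(C) *The mean of the quadratic form.* Let $H$ be the operator with kernel $\frac{n-1}n\mathbf E(G_{12}\mid X_1=x,X_2=y)$, and put $\bar G=m+H$. Then $\mathbf E\,\mathbf k_x'G\mathbf u_x=\langle k_x,\bar Gu_x\rangle$. We show that
$$\int|\langle k_x,(\bar G-R_m)k_x\rangle|\,dP(x)\to0.\tag{10}$$

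Take any function $\theta$ with $|\theta|=1$. Let $U=T\theta D_m$, and let $u_x=U(\cdot,x)$ be the columns of its kernel. Then $|u|\le4K^2/3$ and $\|U\|_{HS}^2\le Cn$. Moreover,
$$(G\mathbf u_x)_i=(D_m\theta v_i)(x).$$
Hence $\mathbf P(\max_i|(G\mathbf u)_i|>\delta)\le\mathbf E\,\mu\{|D_m\theta v_1|>\delta\}$. On the event $\|v_1\|_2\le L$, this measure tends to zero uniformly, by (3). It is always at most $C\|v_1\|_2^2/\delta^2$, so the complementary event contributes at most $C/(L\delta)^2$, by (7). Thus (8) holds.

Now $\operatorname{trace}(HU)=\mathbf E\sum_{i\ne j}G_{ij}u_{X_i}(X_j)$. By (5) and (6), $G$ differs from the corresponding block of $G^+$ by a rank-one matrix of norm at most $1/\eta$. Replacing $G$ by that block costs $O(\sqrt n)$. Exchangeability and (5) then give
$$\operatorname{trace}(HU)=-(n-1)\,\mathbf E\big(G^+_{00}\,\mathbf k'G\mathbf u\big)+O(\sqrt n).$$
The same rank-one bound gives
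$$\mathbf E|G^+_{11}-G_{11}|\le1/(n\eta).\tag{11}$$
By (9) and (11), $\operatorname{trace}(HU)=-\operatorname{trace}(mT\bar GU)+o(n)$. Since $H+mT\bar G=(1+mT)(\bar G-R_m)$, this says that
$$\operatorname{trace}\big((\bar G-R_m)T\theta T\big)=\int\theta(x)\langle k_x,(\bar G-R_m)k_x\rangle\,d\mu(x)=o(n).$$
Choosing $\theta$ to make the integrand nonnegative proves (10).

(D) *The fluctuation of the quadratic form.* Write $k=a+b$, where $a=k1_{|k|\le\varepsilon_n}$. Along a subsequence, the images under $|k|$ of the measures $k^2\,dP\,d\mu$ converge weakly. Let $\varepsilon_n\to0$ so slowly that $\chi(k^2)/\varepsilon_n^2\to0$ and
$$\lim_{\varepsilon\to0}\limsup_n\iint b^21_{|b|\le\varepsilon}\,dP\,d\mu=0.\tag{12}$$
Since $|b|\le k^2/\varepsilon_n$, we have $\chi(a)\to0$. Decompose
$$\mathbf k'G\mathbf k=\mathbf a'G\mathbf k+\mathbf b'G\mathbf a+\sum_{i\ne j}\mathbf b_i\mathbf b_jG_{ij}+S,\qquad S=\sum_j\mathbf b_j^2G_{jj}.\tag{13}$$

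• *Control of the first two terms.* We show that $a$ satisfies (8). Fix $\delta>0$ and put
$$\delta'=\delta^2\eta^2/2,\qquad Q(x,y)=\mathbf a_x'\mathbf a_y,\qquad r(x)=\int|Q(x,y)|1_{|Q(x,y)|>\delta'}\,d\mu(y).$$
We have $\mathbf EQ(x,\cdot)=T_aa_x$. Since $Q$ is a sum of independent terms,
$$\mathbf E(Q-\mathbf EQ)^4\le C\varepsilon_n^2\langle a_x^2,a_y^2\rangle,$$
and the integral of this bound in $y$ is $O(\varepsilon_n^2)$. Together with (3), this gives $\sup_x\mathbf Er(x)\to0$.

For $\tau>0$, let $B_i=\{x:|(G\mathbf a_x)_i|>\delta,\ r(x)\le\tau\}$. Integrate $(G\mathbf a_x)_i$ against its conjugate phase over $B_i$, and use $|Ge_i|\le1/\eta$. We get
$$\delta^2\eta^2\mu(B_i)^2\le\iint_{B_i\times B_i}|Q|\,d\mu\,d\mu\le\delta'\mu(B_i)^2+\tau\mu(B_i).$$
So $P(B_i)\le\tau/(n\delta')$, and
$$\mathbf P\big(\max_i|(G\mathbf a)_i|>\delta\big)\le\mathbf P(r(X_0)>\tau)+\tau/\delta'.$$
Letting $n\to\infty$ and then $\tau\to0$ proves (8). Hence (9) applies to $\mathbf a'G\mathbf k$.

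In $\mathbf b'G\mathbf a$, the entries of $\mathbf b$ of modulus above $\varepsilon$ contribute at most $\varepsilon^{-1}|\mathbf k|^2\max_i|(G\mathbf a)_i|$. The others are controlled by (12) and the Cauchy–Schwarz inequality. So this term tends to zero in $L^1$.

• *Control of the third term.* Let $\gamma_{ij}\ge0$ be functions of $X_1,\dots,X_n$ with $\sum_j\gamma_{ij}^2\le C$. Integrating over $X_0$ and applying Cauchy–Schwarz gives
$$\mathbf E\sum_{i\ne j}\mathbf k_i^2\mathbf k_j^2\gamma_{ij}=\frac1n\mathbf E\sum_{i\ne j}\langle k_{X_i}^2,k_{X_j}^2\rangle\gamma_{ij}\le C\sup_x\|T_{k^2}k_x^2\|_2\le C\chi(k^2).\tag{14}$$
With $\gamma_{ij}=|G_{ij}|$, the third term of (13) is $O(\chi(k^2)/\varepsilon_n^2)=o(1)$ in $L^1$.

• *Poisson approximation of the last term.* Fix $\zeta\in\mathbb C$. For $0\le t\le1$, let
$$\phi_x(t)=\mathbf E\big(e^{\mathrm it\operatorname{Re}\zeta S}\mid X_0=x\big).$$
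Let $S^{(j)}$ be $S$ computed without $X_j$. Then
$$|S-\mathbf b_j^2G_{jj}-S^{(j)}|\le\sum_{l\ne j}\mathbf k_l^2\gamma_{jl},\qquad\gamma_{jl}=|G_{jl}|^2/|G_{jj}|,$$
and $\sum_l\gamma_{jl}\le1/\eta$. In particular, $\mathbf E|S-S^{(1)}|=O(1/n)$. By (14) and exchangeability,
$$\phi_x'(t)=\mathrm i\,\mathbf E\big(A(x)e^{\mathrm it\operatorname{Re}\zeta S^{(1)}}\mid X_0=x\big)+o(1)$$
in $L^1(P)$, uniformly in $t$. Here
$$A(x)=\int y(w)e^{\mathrm ity(w)}d\mu(w),\qquad y(w)=b(x,w)^2\operatorname{Re}\zeta g(w),$$
and $g(w)$ is the value of $G_{11}$ when $X_1=w$.

Removing $X_i$, $i\ge2$, changes $g(w)$ by at most
$$\Delta_i(w)=\min\big(2/\eta,\ \eta^{-2}|v_i(w)|^2/|G_{ii}|\big),$$
where $v_i$ and $G_{ii}$ now refer to the sample $X_2,\dots,X_n$. The proof of (7) applies to that sample too. The corresponding change of $A$ is at most $CT_{k^2}\Delta_i$. By Efron–Stein,
$$\int\operatorname{var}A(x)\,dP\le C\,\mathbf E\|T_{k^2}\Delta_2\|_2^2\le C\chi(k^2)^2\,\mathbf E(1+\|\Delta_2\|_1^2)\to0.$$
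Hence $\phi_x'(t)=\mathrm i\,\mathbf EA(x)\,\phi_x(t)+o(1)$, and $\mathbf EA(x)$ is bounded.

The characteristic function of $\sum_jb(x,w_j)^2Z_{w_j}$, with marks drawn from $\mathcal L$, solves this differential equation exactly. By Gronwall's lemma, the two characteristic functions differ by $o(1)$ in $L^1(P)$ for each $\zeta$. Both laws have uniformly bounded second moments. Such laws form a compact set for the Wasserstein-1 distance, on which that distance is uniformly equivalent to the Gaussian-weighted $L^1$ distance between characteristic functions. So the averaged Wasserstein-1 distance tends to zero.

• *Final step.* By (10) and (13),
$$\mathbf k'G\mathbf k=\langle k_{X_0},R_mk_{X_0}\rangle+S-\langle b_{X_0}^2,m\rangle+o(1)\qquad\text{in }L^1.$$
Replacing $b^2$ by $k^2$ in the centered Poisson sum adds a centered variable of variance $O(\varepsilon_n^2)$. By (5), the conditional law of $G^+_{00}$ is therefore at distance $o(1)$ from $\Psi\mathcal L$. By (11), it is also at distance $o(1)$ from $\mathcal L$. $\square$

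2.3. *Inner-product kernel matrices on the sphere.* Let the $X_i$ be uniform on the unit sphere of $\mathbb R^p$, and let $\omega$ be the law of $X_1'X_2$. Let $N_\ell$ be the dimension of the space of spherical harmonics of degree $\ell$. Let $P_\ell$ be the corresponding Gegenbauer polynomial, with $P_\ell(1)=1$. On $L^2(\mu)$, the kernel $g(x'y)$ has the eigenvalues
$$\tilde g(\ell)=n\int gP_\ell\,d\omega,\qquad\text{with multiplicities }N_\ell.$$
Give $[-1,1]$ the measure $n\omega$, and give each integer $\ell\ge0$ the mass $N_\ell/n$. In both spaces, $|A|$ denotes the measure of a set $A$. Then
$$\|g\|_2=\|\tilde g\|_2,\qquad\|g\|_\infty\le\|\tilde g\|_1.\tag{15}$$
We write $M_g$ for the matrix $(g(X_i'X_j))$, and $M_g^0$ for the same matrix with zero diagonal.

Let $\phi=\phi_n$ be functions on either space, with image measures $\lambda_n$. For a Lévy measure $\lambda$, we write $\phi\Rightarrow\lambda$ if $(1\wedge t^2)\lambda_n\to(1\wedge t^2)\lambda$ weakly on $\mathbb R$. We call $\phi$ *flat* if it is bounded in $L^2$ and $\|\phi1_{|\phi|>\varepsilon}\|_2\to0$ for every $\varepsilon>0$. This is Lindeberg's condition.

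THEOREM 2.2 (Classification of limit laws). *Let $n,p\to\infty$ in any manner, and let $f=f_n:[-1,1]\to\mathbb R$ be measurable. Say that $f$ has characteristics $(\gamma,\sigma^2,\nu,\Pi)$ if $f=g+h+r$ almost everywhere, where:*

(a) *$g\in L^2$ and $\tilde g\Rightarrow\nu$.*

(b) *$|h|\Rightarrow\Pi$.*

(c) *$r$ and $\tilde r$ are both flat, and $\|r\|_2^2\to\sigma^2$.*

(d) *$f(1)-\int\tilde g^3/(1+\tilde g^2)\to\gamma$.*

*Then the following hold.*

1. *If $f$ has these characteristics, then $F_{M_f}\to W_\Pi\boxplus\rho_{\gamma,\sigma^2,\nu}$ weakly in probability.*
2. *If the measures $\mathbf EF_{M_f}$ are tight, then $f$ has characteristics along a subsequence.*
3. *Every quadruple $(\gamma,\sigma^2,\nu,\Pi)$ occurs for some sequence $(n,p,f)$.*

*Consequently, $F_{M_f}$ converges in probability to a law $F$ if and only if every subsequence has a further subsequence with characteristics satisfying $W_\Pi\boxplus\rho_{\gamma,\sigma^2,\nu}=F$.*

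Two comments place the theorem among earlier results.

- If $\log n=o(p)$, then $N_{\ell+1}/N_\ell\to\infty$ whenever $N_\ell=O(n)$. So $\nu$ is a multiple of a point mass. For $\Pi=0$, one obtains the family of [11, 15, 20]. That family was thus forced by the growth assumptions and a Lindeberg condition.
- The assumption $p\to\infty$ cannot be dropped. For fixed $p$, the indicator of a cap of probability $1/n$, with $f(1)=0$, has characteristics $(0,0,0,\delta_1)$. Its graph has a positive density of triangles. The limit law therefore has a positive third moment, whereas $W_{\delta_1}$ is symmetric.

Part 1 follows from Theorem 2.1 and the uncertainty principle of Lemma A.2. For part 2 we rescale a kernel that has no such decomposition, and show that its matrix must have many large eigenvalues.

PROOF OF THEOREM 2.2. Call a sequence $\phi$ *sparse* if $\|\phi\|_\infty$ and $|\operatorname{supp}\phi|$ are bounded. The $L^2$ norm of a flat sequence on sets of bounded measure tends to zero. In particular, flat and sparse sequences are asymptotically orthogonal.

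(A) *Proof of statement 1.*

• *The bounded case.* Suppose first that $\tilde g$ and $h$ are sparse, $|r|\le1$ and $f(1)=0$. Then $k(x,y)=f(x'y)$ satisfies assumption (a) of Theorem 2.1. By Lemma A.2, $g+r$ is bounded and flat, and the transforms of $h+r$ and $h^2$ are flat.

For any $\phi$, we have $\chi(\phi)\le\varepsilon+\|\tilde\phi1_{|\tilde\phi|>\varepsilon}\|_2$. So $\chi(h+r)\to0$ and $\chi(h^2)\to0$. Let $g_2$ have transform $\tilde g^2$. It is the kernel of $T_g^2$, and it is bounded and flat by Lemma A.2. Bounded flat sequences tend to zero in $L^4$, so
$$\chi(g)^2\le\|g_2\|_4\to0,\qquad\chi((g+r)^2)\le\|g+r\|_4^2\to0.$$
The first bound is Hölder's inequality. Since $f^2\le2(g+r)^2+2h^2$, assumption (b) of Theorem 2.1 holds.

In the present case, $\mathcal R(w)=\sigma^2w+\int t^2w(1-tw)^{-1}d\nu$. Let $m$ be the Stieltjes transform of $W_\Pi\boxplus\rho$ at $z=\mathrm i\eta$. Let $Z$ be the variable in (2) at the point $z-\mathcal R(-m)$. By (1), $\mathbf EZ=m$, and the constant family $Z_x=Z$ is admissible for large $\eta$.

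Insert this family in the right side of (4). Since $\tilde g$ is sparse and $\tilde h+\tilde r$ is flat,
$$\langle k_x,R_mk_x\rangle=\int\frac{m\tilde f^2}{1+m\tilde f}\ \longrightarrow\ \int\frac{mt^2}{1+mt}\,d\nu+m\Big(\sigma^2+\int s^2d\Pi\Big).$$
Since $\|f^2-h^2\|_2\to0$, the centered Poisson sum converges in law to $\sum\xi_j^2Z_j-m\int s^2d\Pi$. The bracket in (4) thus converges in law to
$$z-\mathcal R(-m)+\sum_j\xi_j^2Z_j.$$
By (2), our family is an asymptotic fixed point of the contraction $\Psi$. Theorem 2.1 gives convergence of the Stieltjes transforms on a half-line, and hence weak convergence.

• *Truncation.* In general, choose $\varepsilon$ so that $\pm\varepsilon$ and $\pm1/\varepsilon$ are not atoms of $\nu$ or $\Pi$. Split $\tilde g$ and $h$ into small, middle and large parts at the levels $\varepsilon$ and $1/\varepsilon$. Let $f_\varepsilon$ be the sum of the two middle parts and $r1_{|r|\le1}$. Then
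$$M_f=M^0_{f_\varepsilon}+\big(f(1)-g_{\rm large}(1)\big)\mathrm{Id}+\big(M_{g_{\rm large}}+M^0_{h_{\rm large}}\big)+E.$$
Let $n\to\infty$ and then $\varepsilon\to0$. The third term has expected rank $o(n)$, and $\mathbf E\|E\|_F^2=o(n)$. The bounded case applies to the first term. Since $g_{\rm large}(1)=\int\tilde g_{\rm large}$, the scalar converges, for fixed $\varepsilon$, to
$$\gamma+\int_{|t|\le1/\varepsilon}\frac{t^3}{1+t^2}\,d\nu-\int_{|t|>1/\varepsilon}\frac t{1+t^2}\,d\nu.$$
So the first two terms have a limit law of the stated form, with truncated Lévy measures and a drift that tends to $\gamma$. The perturbation inequalities and the continuity statements of Section 2.1 complete the proof of statement 1.

(B) *Proof of statement 2.* Define
$$d_n(\kappa)=\inf\big\{\|f-g-h\|_2:\ |\operatorname{supp}\tilde g|+|\operatorname{supp}h|\le\kappa\big\}.$$
This is finite, because $h$ can absorb the large values of $f$. We claim that $d_n(\kappa)$ is bounded for every $0<\kappa\le1/500$.

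Suppose instead that $d=d_n(\kappa)\to\infty$ along a subsequence. By tightness, $F_{M_f/d}\to\delta_0$. Write $f/d=g+h+e$, with $\|e\|_2\le2$ and supports as in the definition.

• *The remainder has a large atom.* By Lemma A.3 and statement 1, along a subsequence $F_{M_e^0}$ converges to some $W_\Pi\boxplus\rho_{\gamma,\sigma^2,\nu}$. The drift stays bounded here because $|t^3/(1+t^2)|\le t^2$. The matrix $M_f/d$ differs from $M_e^0+c_n\mathrm{Id}$, for a scalar $c_n$, by a matrix of expected rank at most $\kappa n$. Hence $c_n$ is bounded, and the limit has an atom of mass at least $1-\kappa$. The same is then true of $\rho$ and of $W_\Pi$.

Let $a$ be this atom of $\rho$, and put $m=m_\rho(a+\mathrm i\eta)$. Taking imaginary parts in $-1/m=z-\mathcal R(-m)$ gives
$$\sigma^2|m|^2+\int\Big|\frac{tm}{1+tm}\Big|^2d\nu=1-\frac{\eta|m|^2}{\operatorname{Im}m}\le\kappa.$$
As $\eta\to0$ we have $|m|\to\infty$. By Fatou's lemma, $\sigma=0$ and $\nu(\mathbb R)\le\kappa$.

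Next let $a$ be the atom of $W_\Pi$. Use (2) at $a+\mathrm i\eta$, and put $Y=\eta\operatorname{Im}Z\in[0,1]$. Then
$$\mathbf EY\ge1-\kappa,\qquad Y\le\Big(1+\eta^{-2}\sum\xi_j^2Y_j\Big)^{-1}.$$
So $q=\mathbf P(Y>1/2)$ satisfies $1-2\kappa\le q\le\exp(-q\,\Pi[2\eta,\infty))$. Letting $\eta\to0$ gives $\Pi(0,\infty)\le3\kappa$.

• *The contradiction.* Truncate the components of $e$ at a level that tends slowly to zero. By the preceding bounds,
$$f/d=g'+h'+e',\qquad|\operatorname{supp}\tilde g'|+|\operatorname{supp}h'|\le6\kappa,\qquad\|e'\|_2\to0.$$
The matrix $N=M_{g'}+M^0_{h'}$ has expected rank at most $6\kappa n$. Some scalar shift of $N$ has limit law $\delta_0$. The shift must then tend to zero, so $F_N\to\delta_0$. Lemma A.4 gives
$$|\{|\tilde g'|>1\}|+|\{|h'|>1\}|\le432\kappa^2+o(1)<\kappa.$$
Keep only these parts of $\tilde g'$ and $h'$. The result is an allowed decomposition of $f/d$, with error at most $2\sqrt{6\kappa}+o(1)<1$. This contradicts the definition of $d$, and the claim follows.

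• *Extraction of the characteristics.* Call a sequence *compact* if, for every $\delta>0$, it is eventually the sum of a sparse sequence, one of $L^2$ norm at most $\delta$, and one with support of measure at most $\delta$. Sums of compact sequences are compact. By Prokhorov's theorem, a compact sequence converges in the sense of $\Rightarrow$ along a subsequence.

For each $\kappa\le1/500$, write $f=g_\kappa+h_\kappa+e_\kappa$, with $e_\kappa$ bounded in $L^2$. Use the index $0$ for $\kappa=1/500$. The sum $(g_0-g_\kappa)+(h_0-h_\kappa)$ is bounded in $L^2$. By (15), as in [13],
$$|\langle g,h\rangle|\le|\operatorname{supp}\tilde g|^{1/2}|\operatorname{supp}h|^{1/2}\|g\|_2\|h\|_2.$$
So both summands are bounded in $L^2$. Since $\kappa$ is arbitrary, Chebyshev's inequality shows that $\tilde g_0$ and $h_0$ are compact.

Decompose $e_0$ by Lemma A.3, and add its first two components to $g_0$ and $h_0$. This gives (a)–(c) along a subsequence. Let $\gamma_n$ be the expression in (d). By statement 1, $M_f-\gamma_n\mathrm{Id}$ has a limit law. Tightness forces $\gamma_n$ to be bounded, and a further subsequence satisfies (d).

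(C) *Proof of statement 3.* Fix $p\ge3$ and let $n\to\infty$. Since $N_\ell=o(N_0+\dots+N_\ell)$, the masses $N_\ell/n$ become uniformly small on initial segments of bounded measure. So the distribution of $\tilde g$ can approximate any $\nu$. Since $\omega$ has no atoms, that of $h$ can approximate any $\Pi$.

Let $r$ take the values $\pm\sigma/\sqrt n$. Then $|\tilde r(\ell)|\le\sigma\sqrt{n/N_\ell}$, which is small for all but finitely many $\ell$. The remaining coefficients are small if the sign oscillates fast enough. Finally, $f(1)$ is free. A diagonal choice with $p\to\infty$ finishes the proof. $\square$

2.3.1. *The Gaussian kernel with exponentially many points.* Let $f(t)=e^{\beta pt}$ with $\beta>0$. On the sphere this is a multiple of $\exp(-\beta p\|x-y\|^2/2)$. Suppose that $p^{-1}\log n\to\alpha\in(0,\infty)$. Define $u>0$ and $q,\vartheta\in(0,1)$ by
$$\alpha=(1+u)\log(1+u)-u\log u=-\tfrac12\log(1-q^2),\qquad\vartheta^{-1}-\vartheta=\frac{1+2u}\beta.$$
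Put
$$\beta_1=(1+2u)\sqrt{u(1+u)},\qquad\beta_2=\frac q{2(1-q^2)}.$$
The formula for $\beta_2$ gives $\beta_1$ when $q$ is replaced by $2\sqrt{u(1+u)}/(1+2u)$. This is the inner product at which the Kabatiansky–Levenshtein bound for spherical codes [18] has rate $\alpha$. We always have $\beta_1<\beta_2$, because $\log(1+2u)<\log(1+u)+u/(1+u)<\alpha$.

COROLLARY 2.1. *There are scalars $L_n>0$ and $c_n$ for which the spectral distribution of $M_f/L_n-c_n\mathrm{Id}$ behaves as follows, in probability.*

1. *Let $\beta<\beta_1$, and choose $\ell_n$ with $N_{\ell_n}\le n<N_{\ell_n+1}$. Along any subsequence on which $N_{\ell_n}/n\to c$, it converges to the free semistable law $\rho_{0,0,\nu}$, where*
$$\nu=c\sum_{j\in\mathbb Z}(1+1/u)^j\delta_{\vartheta^j}.$$
2. *If $\beta_1<\beta<\beta_2$, it converges to the standard semicircle law.*
3. *If $\beta>\beta_2$, it converges to the heavy-tailed law $W_\Pi$ with $\Pi(s,\infty)=s^{-2\beta_2/\beta}$.*

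PROOF. By the Funk–Hecke formula, $\tilde f(\ell)$ is proportional to the Bessel function $I_{\ell+p/2-1}(\beta p)$. For $v\ge0$, it is shown in [1] that
$$\frac x{v+1+\sqrt{(v+1)^2+x^2}}\le\frac{I_{v+1}(x)}{I_v(x)}\le\frac x{v+\sqrt{v^2+x^2}}.$$
Stirling's formula gives $\ell_n/p\to u$. When $\ell/p\to u$, it follows that
$$\tilde f(\ell+1)/\tilde f(\ell)\to\vartheta,\qquad N_{\ell+1}/N_\ell\to1+1/u.$$
Both Bessel bounds, and the ratio $N_{\ell+1}/N_\ell$, decrease in $\ell$. Also, $\vartheta^2(1+1/u)-1$ has the sign of $\beta-\beta_1$.

In case 1, take $L_n=\tilde f(\ell_n)$ and $g=f/L_n$. For $j\ge0$, both $N_{\ell_n-j}/n$ and $N_{\ell_n+j}\,\tilde g(\ell_n+j)^2/n$ are bounded by a fixed summable geometric sequence. Hence $\tilde g\Rightarrow\nu$.

In case 2, take $L_n=\|f\|_2$ and $r=f/L_n$. By Laplace's method, the probability measure $nr^2d\omega$ concentrates at the solution $t_*$ of $t/(1-t^2)=2\beta$. Since $t_*<q$, the function $r$ is exponentially small near $t_*$. So $r$ is flat.

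The probability weights $w_\ell=N_\ell\tilde r(\ell)^2/n$ increase geometrically up to $\ell=(u+2\delta)p$, for some $\delta>0$. They therefore concentrate on $\ell\ge(u+\delta)p$. There $\tilde r(\ell)^2\le n/N_\ell\to0$, so $\tilde r$ is flat.

In case 3, choose $q_n\to q$ with $n\omega[q_n,1]=1$. Take $L_n=f(q_n)$ and $h=f/L_n$. In the variable $y=p(t-q_n)$, we have $h=e^{\beta y}$. The density of $\omega$, relative to its value at $y=0$, converges to $e^{-2\beta_2y}$. By log-concavity it is at most $e^{-(2\beta_2+o(1))y}$ for all real $y$. Dominated convergence gives $h\Rightarrow\Pi$.

In each case, choose $c_n$ so that $\gamma=0$ and apply Theorem 2.2. $\square$

2.4. *More general data.* We now remove the rotational symmetry. The coordinates of the data may be dependent, and no regularity is required of $f$.

THEOREM 2.3. *Let $X_i=\Sigma^{1/2}Y_i$, with the $Y_i$ i.i.d. in $\mathbb R^p$. Assume that:*

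(a) *$\|\Sigma\|\le K$ and $\operatorname{trace}\Sigma\ge p/K$.*

(b) *$Y_1$ has mean $0$, identity covariance, and a smooth density $e^{-V}$ with $\|\nabla^2V\|\le K$. It satisfies the Poincaré inequality $\operatorname{var}\phi(Y_1)\le K\,\mathbf E|\nabla\phi(Y_1)|^2$.*

(c) *$\log n=o(\sqrt p)$. If $1$-Lipschitz functions of $Y_1$ are uniformly sub-Gaussian about their means, $\log n=o(p)$ suffices.*

(d) *$f=f_n$ is measurable, $|f|\le K$, and the set $\Omega=\{x:n\mathbf Ef(x'X_1)^2\le K^2\}$ has probability tending to $1$.*

*Let $k$ be obtained from $\bar k(x,y)=f(x'y)1_\Omega(x)1_\Omega(y)$ by centering in each variable. For $\eta\ge40K$, let $m$ be given by (4) for this kernel. Then*
$$\frac1n\operatorname{trace}(M_f^0-\mathrm i\eta)^{-1}-\int m\,dP\to0\qquad\text{in probability.}$$

PROOF. The kernel $k-\bar k$ has bounded rank and modulus at most $3K/\sqrt n$. By the perturbation inequalities, we may replace $M_f^0$ by the matrix of $k$. Assumption (a) of Theorem 2.1 holds with the constant $4K$. It remains to verify assumption (b).

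Let $\varphi$ be real and supported in $\Omega$, with $\|\varphi\|_1\le1$ and $\|\varphi\|_\infty\le1$. Put $\Theta(w)=\int\varphi(y)f(y'w)\,d\mu(y)$. We claim that, uniformly in $\varphi$,
$$n\operatorname{var}\Theta(X_1)\to0.\tag{16}$$
Since $\|\Theta\|_2\le K\|\varphi\|_1$, we may assume that $\|\varphi\|_1\ge\delta$ for a fixed $\delta>0$.

Let $e(y)$ be the unit vector along $\Sigma^{1/2}y$. The Poincaré inequality gives exponential concentration for Lipschitz functions [4]. Apply it to $|\Sigma Y_1|$ and to linear forms of $Y_2$. For each $\varepsilon>0$, we obtain
$$\mathbf P\big(|e(X_1)'e(X_2)|>\varepsilon\big)\le Ce^{-c_\varepsilon\sqrt p}=o(n^{-2}).$$
In the sub-Gaussian case, $\sqrt p$ is replaced by $p$.

Fix an integer $q$. Draw $y_1,\dots,y_q$ independently from $|\varphi|\,d\mu/\|\varphi\|_1$, whose density with respect to $P$ is at most $n/\delta$. With probability $1-o(1)$, the vectors $e(y_j)$ have pairwise inner products at most $1/(2q)$ in modulus. On this event, complete them by an orthonormal basis of their orthogonal complement. The inner products of $Y_1$ with these $p$ vectors satisfy the assumptions of Lemma A.5, with constant $2K$. Therefore
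$$n\operatorname{var}\Big(\frac1q\sum_j\operatorname{sign}\varphi(y_j)\,f(y_j'X_1)\ \Big|\ y_1,\dots,y_q\Big)\le\frac Cq.$$
Off the event, the left side is at most $K^2$. Averaging the sum over the $y_j$ gives $\Theta/\|\varphi\|_1$. Convexity of the variance and $q\to\infty$ prove (16).

Now $T_{\bar k}\varphi=1_\Omega\Theta$ and $\sqrt n\,|\mathbf E\Theta|\le K$. By (16) and $P(\Omega)\to1$, the centered version of $T_{\bar k}\varphi$ tends to zero in $L^2(\mu)$. Centering a test function at most doubles its two norms. Hence $\chi(k)\to0$.

The same argument applies to $f^2$. In that case $|\mathbf E\Theta|\le K^2/n$, so no centering is needed and $\chi(\bar k^2)\to0$. Finally, $\chi(k^2)\le2\chi(\bar k^2)+O(n^{-1/2})$. $\square$

**3. Conclusions.** On high-dimensional spheres, a kernel with a limiting spectral distribution splits, along subsequences, into three parts. One is concentrated in frequency, one is concentrated in space, and one is spread out in both. They contribute a freely infinitely divisible law, a Lévy–Khintchine matrix law and a semicircle law. The contributions combine by free convolution, although all three matrices are built from the same points.

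3.1. *On kernel methods.* The linear behavior found in [15] is the case in which only the harmonics of degree one contribute. More generally, the Gaussian equivalence of [11, 20] corresponds to $\Pi=0$. Corollary 2.1 shows that this condition fails for the Gaussian kernel itself when the dimension is proportional to $\log n$ and the bandwidth is small. The bulk of the spectrum is then governed by nearest neighbors.

3.2. *Limitations.* Our results concern the global spectrum, and give no rates or information on extreme eigenvalues. The classification is proved for the sphere. For the data of Theorem 2.3 we obtain equation (4), but no converse, and discrete data are not covered by that theorem. We have not shown that the law $W_\Pi\boxplus\rho_{\gamma,\sigma^2,\nu}$ determines its characteristics. This is why the convergence criterion is stated along subsequences.

## APPENDIX

**(A) An uncertainty principle in high dimension.** Geometric graphs of bounded degree are known to become tree-like in high dimension [23]. We need a version that is uniform over all sets of inner products and all scales.

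LEMMA A.1. *Let $p\to\infty$, and let $A\subset[-1,1]$ satisfy $0<\omega(A)\to0$. Then*
$$\mathbf P\big(X_2'X_3\in A\mid X_1'X_2\in A,\ X_1'X_3\in A\big)\to0.$$

PROOF. Write $\bar s=\sqrt{1-s^2}$. The density of $\omega$ is $c_p\bar s^{\,p-3}$, where $c_p$ increases with $p$. The two conditioned inner products are independent with law $\omega(\cdot\mid A)$. Call them $s,t$, ordered so that $|s|\ge|t|$.

The third inner product is $r=st+\bar s\bar tU$, where $U$ is an independent coordinate of a uniform unit vector in $\mathbb R^{p-1}$. For $p\ge4$, the density of $U$ is at most $c_p$. So, given $s,t$, the density of $r$ with respect to $\omega$ is at most $\bar s^{-2}\bar r^{-(p-3)}$. Furthermore,
$$\bar r^2=\bar s^2+s^2\bar t^2-2st\bar s\bar tU-\bar s^2\bar t^2U^2\ge\bar s^2\big(1+s^2/2-3U^2\big).$$
For fixed $L$ and large $p$, it follows that
$$\mathbf P(r\in A,\ pU^2\le L\mid s,t)\le C_L\,\omega(A)\,\bar s^{-(p-1)}(1+s^2/2)^{-(p-3)/2}.$$

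Under $\omega$, the variable $\bar s^{\,p-1}$ has an increasing density on $[0,1]$. Hence $\omega\{\bar s^{\,p-1}\le y\}\le y$. So $\omega(A)\bar s^{-(p-1)}\le L$ outside an event of conditional probability at most $2/L$. Outside that event, our bound is at most
$$C_L\min\big(L(1+s^2/2)^{-(p-3)/2},\ \omega(A)\bar s^{-(p-1)}\big).$$
This tends to zero uniformly in $s$: use the first term if $ps^2\to\infty$, and the second if $ps^2$ is bounded. Since $\mathbf P(pU^2>L)\le2/L$, we conclude by letting $L\to\infty$. $\square$

LEMMA A.2. *Let $n,p\to\infty$. If $h$ is sparse, then $\tilde h$ is flat. If $\|g\|_2$ and $|\operatorname{supp}\tilde g|$ are bounded, then $g$ is bounded and flat.*

PROOF. Let $h$ be sparse, and let $S$ be a set of degrees of bounded measure. Define $\pi$ by $\tilde\pi=1_S$. Then $|\pi|\le|S|$ and $\|\pi\|_2^2=|S|$. For any $x$ on the sphere,
$$\|1_S\tilde h\|_2^2=\iint h(x'y)h(x'w)\pi(y'w)\,d\mu(y)\,d\mu(w).$$
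The region $|\pi|\le\delta$ contributes $O(\delta)$. In the rest of the integral, all three inner products lie in $A=\operatorname{supp}h\cup\{|\pi|>\delta\}$. Since $\omega(A)=O(1/n)$, Lemma A.1 shows that this part is $o(1)$. Thus $\|1_S\tilde h\|_2\to0$.

Taking $S=\{|\tilde h|>\varepsilon\}$ proves the first assertion. For the second, $g$ is bounded by (15). Take $S=\operatorname{supp}\tilde g$ and the sparse sequence $h=g1_{|g|>\varepsilon}$. Then $\|h\|_2^2=\langle\tilde g,1_S\tilde h\rangle\to0$. $\square$

LEMMA A.3. *Let $n,p\to\infty$, and let $e$ be bounded in $L^2$. Along a subsequence, $e=g+h+r$ satisfies (a)–(c) of Theorem 2.2. All three terms are bounded in $L^2$, and $\tilde g$ and $h$ are compact.*

PROOF. Along a subsequence, the images of $ne^2d\omega$ under $|e|$ converge vaguely on $[0,\infty)$. Let $h=e1_{|e|>\varepsilon_n}$, where $\varepsilon_n\to0$ so slowly that
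$$\lim_{\varepsilon\to0}\limsup_n\|h1_{|h|\le\varepsilon}\|_2=0.$$
Then $h$ is compact by Chebyshev's inequality, and $e-h$ is flat.

Apply the same construction to the transform of $e-h$. This writes it as $\tilde g+\tilde r$, with $\tilde g$ compact and $\tilde r$ flat. Up to an arbitrarily small $L^2$ error, $\tilde g$ has support of bounded measure. So $g$ is flat by Lemma A.2, and hence $r=e-h-g$ is flat. A further subsequence gives (a)–(c). $\square$

**(B) Sparse and low-rank parts do not cancel.**

LEMMA A.4. *Let $\delta=|\operatorname{supp}\tilde g|+|\operatorname{supp}h|\le1$. The expected fraction of eigenvalues of $M_g+M_h^0$ with modulus above $1/2$ is at least*
$$|\{|\tilde g|>1\}|+|\{|h|>1\}|-12\delta^2-1/n.$$

PROOF. Put $\alpha=|\operatorname{supp}\tilde g|$ and $\beta=|\operatorname{supp}h|$. Consider the graph of nonzero entries of $M_h^0$. By rotational invariance, two edges with a common vertex are present independently. So the expected number of edges that touch another edge is at most $n\beta^2$. Delete them. This is a perturbation of expected rank at most $2n\beta^2$. Let $J$ be the set of endpoints of the remaining edges.

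Take an $L^2(\mu)$-orthonormal basis of the harmonics with degrees in $\operatorname{supp}\tilde g$. Let $\Phi$ be the matrix of its values at the $X_i$. The rows of $\Phi$ are independent with squared norm $\alpha$, and $\mathbf E\Phi'\Phi=\mathrm{Id}$. The modified matrix is $V\Lambda V'$, where $V$ consists of the columns of $\Phi$ and the coordinate vectors indexed by $J$.

The matrix $\Lambda$ is block diagonal. Its singular values are the $|\tilde g(\ell)|$, with multiplicities $N_\ell$, and the moduli of the remaining edge weights, each taken twice. The expected number of them above $1$ is at least
$$n|\{|\tilde g|>1\}|+(n-1)|\{|h|>1\}|-2n\beta^2.$$

The matrix $Q=V'V$ satisfies $\mathbf E\|Q-\mathrm{Id}\|_F^2\le n\alpha^2+2n\alpha\beta\le n\delta^2$. On average, it has at most $4n\delta^2$ eigenvalues below $1/2$. The nonzero eigenvalues of $V\Lambda V'$ are those of $Q^{1/2}\Lambda Q^{1/2}$. Raising the small eigenvalues of $Q$ to $1/2$ perturbs the latter matrix by expected rank at most $8n\delta^2$. After this change, its singular values are at least half those of $\Lambda$. Adding the losses proves the lemma. $\square$

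**(C) A variance inequality.** For strongly log-concave densities, the following inequality is a consequence of the stronger results of [2]. We use the standard duality argument based on Bochner's formula.

LEMMA A.5. *Let $Y=(y_1,\dots,y_p)$ have a smooth density $e^{-V}$, with $\|\nabla^2V\|\le K$ and Poincaré constant at most $K$. For square-integrable $\phi_j(y_j)$,*
$$\operatorname{var}\sum_j\phi_j(y_j)\le(1+2K^2)\sum_j\operatorname{var}\phi_j(y_j).$$

PROOF. We may center the $\phi_j$. Let $L_j=\partial_j^2-\partial_jV\,\partial_j$ and $L=\sum_jL_j$. For $u\in C_c^\infty$, integration by parts gives
$$\mathbf E(L_ju)^2=\mathbf E\big[(\partial_j^2u)^2+\partial_j^2V\,(\partial_ju)^2\big],\qquad\mathbf E(Lu)^2=\mathbf E\big[\|\nabla^2u\|_F^2+\nabla u'\,\nabla^2V\,\nabla u\big].$$
The Poincaré inequality gives $\mathbf E|\nabla u|^2\le K\,\mathbf E(Lu)^2$. Hence
$$\sum_j\mathbf E(L_ju)^2\le(1+2K^2)\,\mathbf E(Lu)^2.$$
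Given the coordinates other than $y_j$, the variable $L_ju$ has mean zero. Therefore
$$\mathbf E\Big(Lu\sum_j\phi_j\Big)=\sum_j\mathbf E(\phi_jL_ju)\le\Big((1+2K^2)\,\mathbf E(Lu)^2\sum_j\mathbf E\phi_j^2\Big)^{1/2}.$$
The operator $L$ is essentially self-adjoint on $C_c^\infty$ ([4], Section 3.2), and its kernel consists of the constants. So the functions $Lu$ are dense among the centered square-integrable functions, and the lemma follows. $\square$
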